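\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[The Penrose inequality for null shells]{A Single-Point Blow-Up and the Penrose Inequality\\ for Null Shells in Minkowski Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

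\begin{document}
\begin{abstract}
Let $\Sigma$ be a closed spacelike submanifold of codimension two in
Minkowski space $\R^{m+1,1}$ whose past outgoing light rays never focus.
Penrose's collapsing-shell argument predicts a sharp lower bound for the
total outer null expansion of $\Sigma$ in terms of its area. We prove
this bound for every such $\Sigma$ and every $m\ge2$. Equality holds only
for round spheres. The total expansion equals
$\int_\Sigma\theta(1+|\nabla t|^2)$, where $\theta$ is the expansion of
the past outgoing rays and $t$ is the time coordinate. We show that the
bound holds with $c|\nabla t|^2$ in place of $|\nabla t|^2$ if and only
if $c\ge(m+2)/(2m+2)$. This constant comes from a quadratic-scale blow-up
at one point of the sphere, in which the curvature of a radial profile is
redistributed. The matching global estimate uses optimal transport on the
sphere of null directions with an equal-area cost. A second
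redistribution shows that positivity of $\theta$ alone does not suffice.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{The shell conjecture}
Fix $m\ge2$. Give $\R^{m+1,1}$ the coordinates $(t,x)$ and the metric
$-\mathrm dt^2+|\mathrm dx|^2$. By a \emph{surface} we mean a smooth
spacelike immersion of a closed connected $m$-manifold $\Sigma$, together
with a smooth null normal field
\[
 L=(-1,\nu),\qquad \nu:\Sigma\to\Sph^m .
\]
Its \emph{null shape operator} $S$ and its expansion $\theta$ are defined by
\[
 \ip{Sv}{w}=\ip{D_vL}{w},\qquad \theta=\tr S .
\]
We call $\Sigma$ \emph{null convex} if $S\ge0$. This says that the rays
which leave $\Sigma$ in the past direction $L$ never focus. It is the
situation of a shell of radiation that falls in from past null infinity.

Let $\ell$ be the other null normal, normalized by $\ip L\ell=2$, and
let $\theta_\ell=\dv_\Sigma\ell$. Write $\mu$ for the area measure,
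$|\Sigma|$ for the total area, and put
\[
 \omega=|\Sph^m|,\qquad \Psi(a)=m\,\omega^{1/m}a^{(m-1)/m}.
\]
A round sphere of radius $R$ in $\{t=0\}$ has $\ell=(1,\nu)$ and
$\theta_\ell=m/R$. So its total expansion is $\Psi(|\Sigma|)$. The shell
conjecture, also called the Gibbons--Penrose inequality, asserts that
\begin{equation}\label{eq:conj}
 \int_\Sigma\theta_\ell\dd\mu\ \ge\ \Psi(|\Sigma|)
\end{equation}
for every null convex surface \cite{Penrose,Gibbons,Mars,MS1}.

For $m=2$ this is the setting in which Penrose proposed his inequality in
1973. If $\Sigma$ is marginally trapped as seen from outside the shell,
the shell has energy $E=\frac1{16\pi}\int_\Sigma\theta_\ell\dd\mu$.
Cosmic censorship and the area theorem then predict
$|\Sigma|\le16\pi E^2$, which is \eqref{eq:conj}. The inside of the shell
is flat, so the prediction concerns Minkowski geometry alone.

\subsection{Earlier results}
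Gibbons observed that for surfaces in a hyperplane $\{t=\text{const}\}$,
\eqref{eq:conj} is Minkowski's inequality for convex bodies. Tod
\cite{Tod} proved it for $m=2$ and surfaces on the light cone of a point,
where it becomes a Sobolev inequality. Gibbons \cite{Gibbons} later
proposed to reduce the general case to a hyperplane by projection. Mars
\cite{Mars} pointed out a gap in that reduction.

Mars and Soria \cite{MS1} treated light cones in all dimensions. They
also rewrote \eqref{eq:conj} as an inequality for two functions on
$\Sph^m$, and verified it for $m=2$ under an extra condition on those
functions. Brendle and Wang \cite{BW} proved it for $m=2$ when the
projection of $\Sigma$ to a hyperplane is convex; see also \cite{MS2}.
Using the inequality of Brendle, Hung and Wang \cite{BHW}, they also
treated star-shaped mean-convex surfaces in a hyperboloid. Each of these
results ties the time function of $\Sigma$ to its shape. We know of no
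earlier proof of \eqref{eq:conj} for an arbitrary time function, even
when $m=2$.

The theorems of Huisken and Ilmanen \cite{HI} and Bray \cite{Bray} concern
time-symmetric initial data. Li and Li \cite{LiLi} and Fogagnolo and
Mazzieri \cite{FM} recently extended Minkowski's inequality to
mean-convex surfaces in $\R^3$. In our notation they weaken convexity and
keep $t$ constant. We keep convexity and leave $t$ free.

Our starting point is the single-point method of R.~Zhang and N.~Zhang
\cite{ZZ} for the P\'olya--Szeg\H{o} capacity--area problem. They blow up
a convex surface at one point on the quadratic scale and redistribute the
curvature of a radial profile. After the first-order terms cancel, the
sign of the remaining gradient term decides minimality. An earlier
single-point argument, for the volume product, is due to Reisner,
Sch\"utt and Werner \cite{RSW}. Our transport lemma follows McCann
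\cite{McCann} and Cordero-Erausquin, McCann and Schmuckenschl\"ager
\cite{CMS}. Pairing the Hessian of a transport potential with a positive
tensor and integrating by parts is a known device; see Chang and Wang
\cite{CW} and Serre \cite{Serre}. Here the tensor is not divergence-free,
and its divergence has to be absorbed.

\subsection{Main results}
For $c\in\R$ define
\begin{equation}\label{eq:J}
 J_c(\Sigma)=\int_\Sigma\theta\bigl(1+c|\nabla t|^2\bigr)\dd\mu,
 \qquad c_m=\frac{m+2}{2(m+1)},
\end{equation}
where $\nabla t$ is the gradient of the time coordinate on $\Sigma$.

\begin{theorem}\label{thm:main}
Let $m\ge2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item If $c\ge c_m$, every null convex surface satisfies
$J_c(\Sigma)\ge\Psi(|\Sigma|)$.
\item If $c>c_m$, equality holds exactly for the round spheres in the
hyperplanes $\{t=\mathrm{const}\}$.
\item If $c<c_m$, there are surfaces $\Sigma_\varepsilon$ with $S>0$ and
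a constant $\lambda>0$ such that
\[
 J_c(\Sigma_\varepsilon)-\Psi(|\Sigma_\varepsilon|)
 =-\lambda\varepsilon^{m+2}+o(\varepsilon^{m+2})
 \qquad(\varepsilon\downarrow0).
\]
They agree with the unit sphere of $\{t=0\}$ outside a ball of radius
$O(\varepsilon)$ and converge to it in $C^1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:penrose}
The shell conjecture \eqref{eq:conj} holds for all $m\ge2$. Equality
holds exactly for the round spheres in the hyperplanes
$\{t=\mathrm{const}\}$.
\end{corollary}
\begin{proof}
Decompose the constant field $\partial_t$ along $\Sigma$. Its tangential
part is $-\nabla t$. The relations $\ip{\partial_t}L=1$ and
$\ip{\partial_t}{\partial_t}=-1$ give
\[
 \partial_t=-\tfrac12\bigl(1+|\nabla t|^2\bigr)L+\tfrac12\ell-\nabla t .
\]
Taking the divergence along $\Sigma$, we get
$\theta_\ell=\theta(1+|\nabla t|^2)+2\Delta t$. So every surface satisfies
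\begin{equation}\label{eq:J1}
 \int_\Sigma\theta_\ell\dd\mu=J_1(\Sigma).
\end{equation}
Since $c_m<1$, parts (i) and (ii) of Theorem~\ref{thm:main} apply.
\end{proof}

The left side of \eqref{eq:conj} is the time component of the vector
\[
 \Pi=-\int_\Sigma\theta_\ell\,L\dd\mu\in\R^{m+1,1}.
\]
The inequality also holds for the length of this vector. For a marginally
trapped shell with $m=2$, that length is $16\pi$ times the rest mass.

\begin{corollary}\label{cor:mass}
For a null convex surface, $\Pi$ is future timelike and
$\sqrt{-\ip\Pi\Pi}\ge\Psi(|\Sigma|)$. Equality holds exactly for round
spheres in spacelike hyperplanes.
\end{corollary}

Section~\ref{sec:conseq} also gives a consequence in hyperbolic space.
Our last result shows that the hypothesis on $S$ cannot be replaced by a
hypothesis on its trace.

\begin{theorem}\label{thm:mean}
For every $m\ge2$ and $c\in\R$ there are surfaces with $\theta>0$,
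arbitrarily $C^1$-close to the unit sphere, such that
$J_c(\Sigma)<\Psi(|\Sigma|)$. In particular, \eqref{eq:conj} fails for
some surfaces with $\theta>0$.
\end{theorem}

\subsection{The local model and its global form}
Modify the unit sphere on a patch of width $\varepsilon$. Push it inward
by $\varepsilon^2\Phi$ and then along $L$ by $\varepsilon^2b\Phi$, where
$\Phi$ is radial and $b$ is a constant. The blow-up is the graph of
$G=\frac12|z|^2+\Phi$. Two cancellations occur. The radial curvature
$G''$ is only redistributed, so $\Phi$ has compact support. The sphere is
critical for $J_c-\Psi$, so the terms linear in $\Phi$ drop out.

What remains has order $\varepsilon^{m+2}$ and is a weighted integral of
$|D\Phi|^2$. For $b=1/(2c)$ the tangential curvature $G'/r$ enters the
weight with the coefficient
\[
 \frac13-\frac1{4c}.
\]
The other parts of the weight are nonnegative for convex $G$. So at $c=1$
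no radial convex redistribution lowers the functional. For smaller $c$,
moving all the curvature of a disk to its center gives a descent exactly
when $c<c_m$.

The global proof is a nonlinear form of this calculation. The gradient of
a transport potential takes the place of $D\Phi$. The Hessian of the cost
supplies the term $\frac13$, and completing a square in $\nabla t$ costs
the term $\frac1{4c}$. The quadratic cost would give $c=\frac34$. An
equal-area cost reaches the value $c_m$ found by the blow-up.

\subsection{Scope}
We work only in a flat background. The Schwarzschild version in \cite{BW}
and the Penrose inequality on general null hypersurfaces are not
addressed. We do not classify equality when $c=c_m$. The surfaces of
Theorem~\ref{thm:mean} are not claimed to satisfy $\theta_\ell\ge0$.

\section{Preliminaries and notation}\label{sec:prelim}
\subsection{Displacement along null rays}
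Let $X=(t,x)$ be the position of a surface. Orthogonality to $L$ means
$\mathrm dx\cdot\nu=-\mathrm dt$. So
$\iota=\mathrm dx+\nu\,\mathrm dt$ maps $T\Sigma$ isometrically onto
$\nu^\perp\subset\R^{m+1}$, and $\mathrm d\nu=\iota S$. If $t$ is
constant, $S$ is the Euclidean shape operator.

Let $\tau$ be a smooth function on $\Sigma$ with $I+\tau S>0$. Then
$X+\tau L$ is a surface with the same null normal $L$, and its map
$\iota$ is $\iota(I+\tau S)$. Hence
\begin{equation}\label{eq:shift}
 S_\tau=S(I+\tau S)^{-1},\qquad
 \dd\mu_\tau=\det(I+\tau S)\dd\mu .
\end{equation}
Null convexity is preserved. With $\sigma_k$ the elementary symmetric
functions of the eigenvalues, we get
\begin{equation}\label{eq:shift2}
 \dd\mu_\tau=\bigl(1+\sigma_1(S)\tau+O(\tau^2)\bigr)\dd\mu,\qquad
 \theta_\tau\dd\mu_\tau=\bigl(\sigma_1(S)+2\sigma_2(S)\tau+O(\tau^2)\bigr)\dd\mu .
\end{equation}
The errors are uniform when $S$ is bounded.

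\subsection{Support functions and the cofactor tensor}
Suppose $S>0$. Then $\nu$ is a covering map, hence a diffeomorphism onto
$\Sph^m$. We use it to parametrize $\Sigma$, as in \cite{MS1}. The
function $h=x\cdot\nu+t$ satisfies $\mathrm dh=x\cdot\mathrm d\nu$. So
$x=\nabla h+(h-t)\nu$, with derivatives taken on the round sphere, and
\begin{equation}\label{eq:A}
 \iota=A:=\nabla^2h+(h-t)I,\qquad S=A^{-1}.
\end{equation}
At a given point choose an orthonormal frame of $\Sph^m$ in which
$A^{-1}$ is diagonal, with entries $\kappa_j>0$. Denote derivatives in
this frame by subscripts, and the round measure by $\mathrm dp$. Then
\begin{equation}\label{eq:gauss}
 \dd\mu=\det A\dd p,\qquad \theta=\sum_j\kappa_j,\qquad
 |\nabla t|_\Sigma^2=\sum_j\kappa_j^2t_j^2 .
\end{equation}

\begin{lemma}\label{lem:cof}
The tensor $U=\cof A=(\det A)A^{-1}$ on $\Sph^m$ satisfies, in this frame,
\[
 (\dv U)_j=-\det A\;\kappa_j(\theta-\kappa_j)\,t_j .
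\]
\end{lemma}
\begin{proof}
Fix the point $p$ and write $A=A_0-(t-t(p))I$, where
$A_0=\nabla^2h+(h-t(p))I$. The tensor $A_0$ is a Codazzi tensor, so
$\cof A_0$ is divergence-free. At $p$ we therefore have
\[
 \dv U=-\Bigl(\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\cof(A+sI)\Bigr)\nabla t .
\]
The matrix $\cof(A+sI)$ is diagonal with entries
$\prod_{i\ne j}(\kappa_i^{-1}+s)$. Their derivatives at $s=0$ are
$\det A\;\kappa_j(\theta-\kappa_j)$.
\end{proof}

\subsection{Semiconvex functions and Kantorovich duality}
A function $u$ on $\Sph^m$ is \emph{semiconvex} if, for some $C$, the
function $u(\alpha(s))+Cs^2/2$ is convex along every unit-speed geodesic
$\alpha$. We use three standard facts.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.5em]
\item A semiconvex function is Lipschitz. At almost every point it has a
second-order Taylor expansion with Hessian $\nabla^2u$. At such an
\emph{Alexandrov point}, $\nabla u$ is differentiable relative to the set
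where it exists, with derivative $\nabla^2u$ \cite[Chapter~14]{Villani}.
\item The distributional Hessian of $u$ is a measure with absolutely
continuous part $\nabla^2u$ and positive semidefinite singular part
\cite[Chapter~6]{EG}. So every smooth symmetric tensor field $U\ge0$
satisfies
\begin{equation}\label{eq:parts}
 \int_{\Sph^m}U:\nabla^2u\dd p\le-\int_{\Sph^m}\dv U\cdot\nabla u\dd p .
\end{equation}
\item Let $\Gamma$ be continuous on $\Sph^m\times\Sph^m$, and let two
probability measures on $\Sph^m$ be given. There are a coupling $\varpi$ of
these measures and a continuous function $v$ such that
\begin{equation}\label{eq:potential}
 u(p)=\max_q\,\{-\Gamma(p,q)-v(q)\}
\end{equation}
is attained at $q$ whenever $(p,q)\in\operatorname{supp}\varpi$
\cite[Theorem~5.10]{Villani}.
\end{enumerate}

\subsection{Notation conventions}
We write $B:B'=\tr(BB')$ for symmetric tensors. The variable $z\in\R^m$ is
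the blow-up coordinate, $r=|z|$, and $D$ is the derivative in $z$ when
applied to functions on $\R^m$. The letters $p,q$ denote points of
$\Sph^m$, and $\psi$ denotes their distance. For a symmetric
$m\times m$ matrix $B$ put
\[
 W(B)=2\sigma_2(B)-(m-1)\sigma_1(B).
\]
Note that $W(I)=0$.

\section{Model perturbations at a single point}\label{sec:model}
\subsection{The quadratic-scale blow-up}
Let $\Phi,\Theta\in C_c^\infty(\R^m)$ and $G=\frac12|z|^2+\Phi$. In normal
coordinates $y$ at a point of $\Sph^m$, set
\[
 \varphi_\varepsilon=\varepsilon^2\Phi(y/\varepsilon),\qquad
 \tau_\varepsilon=\varepsilon^2\Theta(y/\varepsilon),
\]
and extend both by zero. Let $Y_\varepsilon$ be the radial graph
$\{(1-\varphi_\varepsilon(p))p\}$ in $\{t=0\}$, with its outward normal.
Let $\Sigma_\varepsilon$ be the displacement of $Y_\varepsilon$ by
$\tau_\varepsilon L$. It agrees with the unit sphere outside a patch of
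diameter $O(\varepsilon)$ and converges to it in $C^1$.

\begin{lemma}\label{lem:blowup}
On the modified patch, the operator $S$ of $\Sigma_\varepsilon$ at
$y=\varepsilon z$ equals $D^2G(z)+o(1)$, uniformly in $z$. Moreover,
\[
 J_c(\Sigma_\varepsilon)-\Psi(|\Sigma_\varepsilon|)
 =\varepsilon^{m+2}\mathcal E_c(\Phi,\Theta)+o(\varepsilon^{m+2}),
\]
where
\begin{equation}\label{eq:E}
 \mathcal E_c(\Phi,\Theta)=\int_{\R^m}\Bigl(
 -\Phi\int_0^1W(I+sD^2\Phi)\dd s+\Theta\,W(D^2G)
 +c\,\Delta G\,|D\Theta|^2\Bigr)\dd z .
\end{equation}
\end{lemma}
\begin{proof}
Join the sphere to $Y_\varepsilon$ by the radial graphs of
$1-s\varphi_\varepsilon$, $0\le s\le1$. Their slopes are
$O(\varepsilon)$. So their shape operators are $I+sD^2\Phi(z)+o(1)$, and
their outward normal speed is $-\varepsilon^2\Phi(z)(1+o(1))$. The patch
has area element $\varepsilon^m(1+o(1))\dd z$. With \eqref{eq:shift} this
proves the first assertion.

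Put $F=\int\theta\dd\mu-(m-1)|\Sigma|$. The unit sphere has $F=\omega$.
Under a Euclidean normal speed $\zeta$, the area has derivative
$\int\sigma_1\zeta$ and the total mean curvature has derivative
$\int2\sigma_2\zeta$. So $F$ has derivative $\int W\zeta$, and integration
in $s$ gives the first term of \eqref{eq:E}. By \eqref{eq:shift2}, the
null displacement changes $F$ by
$\int W\tau_\varepsilon\dd\mu+O(\varepsilon^{m+4})$. This gives the second
term. On $\Sigma_\varepsilon$ we have $t=-\tau_\varepsilon$, so
$\theta|\nabla t|^2=\varepsilon^2(\Delta G\,|D\Theta|^2+o(1))$. This gives
the third.

The same formulas show that
$|\Sigma_\varepsilon|-\omega=O(\varepsilon^{m+2})$. Finally,
$\Psi(a)=\omega+(m-1)a+O((a-\omega)^2)$ near $a=\omega$.
\end{proof}

\subsection{Redistribution of radial curvature}
A \emph{profile} is a smooth function $\gamma$ on $[0,\infty)$ which is a
multiple of $r$ near $0$ and equals $r$ for $r\ge1$. Its curvature measure
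$\gamma'\dd r$ has the same total mass on $[0,1]$ as $\mathrm dr$. Hence
\begin{equation}\label{eq:Phi}
 \Phi(z)=\int_1^{|z|}\bigl(\gamma(r)-r\bigr)\dd r
\end{equation}
is smooth and supported in the closed unit ball. The eigenvalues of
$D^2G$ are $\gamma'$ and $\gamma/r$, the latter with multiplicity $m-1$.

\begin{lemma}\label{lem:radial}
For every profile and every $b\in\R$,
\[
 \frac{\mathcal E_c(\Phi,b\Phi)}{|\Sph^{m-1}|}
 =\int_0^1\Bigl\{(m-1)r^{m-2}\Bigl[\Bigl(\frac13-b+cb^2\Bigr)\gamma+\frac r6\Bigr]
 +cb^2r^{m-1}\gamma'\Bigr\}(\gamma-r)^2\dd r .
\]
\end{lemma}
\begin{proof}
From the eigenvalues we find
\[
 r^{m-1}\Delta G=(r^{m-1}\gamma)',\qquad
 r^{m-1}W(D^2G)=(m-1)\bigl(r^{m-2}\gamma(\gamma-r)\bigr)'.
\]
The matrix $I+sD^2\Phi$ corresponds to the profile
$\gamma_s=r+s(\gamma-r)$. Integrate the first two terms of \eqref{eq:E} by
parts, using $\Phi'=\gamma-r$. There are no boundary terms. Since
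$\int_0^1s\gamma_s\dd s=\gamma/3+r/6$, the three terms become
$|\Sph^{m-1}|$ times the integrals of $(\gamma-r)^2$ against
\[
 (m-1)r^{m-2}\Bigl(\frac\gamma3+\frac r6\Bigr),\qquad
 -b(m-1)r^{m-2}\gamma,\qquad cb^2(r^{m-1}\gamma)' .
\]
Their sum is the stated expression.
\end{proof}

We now move almost all of the curvature to the center, so that the graph
of $G$ is close to a cone over the unit ball.

\begin{lemma}\label{lem:cone}
If $c<c_m$, there are a profile with $\gamma'>0$ and a number $b$ such
that $\mathcal E_c(\Phi,b\Phi)<0$.
\end{lemma}
\begin{proof}
For small $\eta>0$ choose a profile with $\gamma'>0$ and
$\gamma(\eta)=1-\eta$. Then $0\le\gamma\le1$ on $[0,1]$, and
$\gamma\to1$ on $(0,1]$ as $\eta\downarrow0$. Splitting the integral at
$r=\eta$ gives
\[
 0\le\int_0^1r^{m-1}\gamma'(\gamma-r)^2\dd r\le\eta^{m-1}+\eta .
\]
We have $\int_0^1r^{k-1}(1-r)^2\dd r=2/(k(k+1)(k+2))$. So the right side
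in Lemma~\ref{lem:radial} tends to
\[
 \frac2{m(m+1)}\Bigl(\frac13-b+cb^2+\frac{m-1}{6(m+2)}\Bigr)
 =\frac2{m(m+1)}\Bigl(\frac1{4c_m}-b+cb^2\Bigr).
\]
For $b=1/(2c_m)$ the last bracket equals $(c-c_m)/(4c_m^2)$, which is
negative.
\end{proof}

\section{Transport estimates}\label{sec:transport}
\subsection{The equal-area cost}
For $0\le\psi\le\pi$ define
\begin{equation}\label{eq:f}
 f(\psi)=\Bigl(m\int_0^\psi\sin^{m-1}s\dd s\Bigr)^{1/m}.
\end{equation}
A Euclidean ball of radius $f(\psi)$ has the volume of a spherical cap of
radius $\psi$. Near $0$ the function $f$ extends to a smooth odd function
with $f'(0)=1$. The constant of Lemma~\ref{lem:cone} reappears in the
next lemma.

\begin{lemma}\label{lem:profile}
For $0<\psi<\pi$,
\begin{equation}\label{eq:fprop}
 f'\Bigl(\frac f{\sin\psi}\Bigr)^{m-1}=1,\qquad 0<f'\le1,\qquad
 f\cot\psi\le1-\frac{f^2}{4c_m}.
\end{equation}
\end{lemma}
\begin{proof}
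Differentiating $f^m$ gives the first identity. Also
$f^m\ge m\int_0^\psi\sin^{m-1}s\cos s\dd s=\sin^m\psi$, so $0<f'\le1$.

Regard $a=f/\sin\psi$ and $w=f\cot\psi$ as functions of $f$. Then
$a^2=w^2+f^2$ and $\mathrm d\psi/\mathrm df=a^{m-1}$. It follows that
\[
 f\frac{\mathrm dw}{\mathrm df}=w-a^{m+1}.
\]
Bernoulli's inequality and $w^2-1\ge2(w-1)$ give
\[
 a^{m+1}\ge1+\frac{m+1}2(a^2-1)\ge1+(m+1)(w-1)+\frac{m+1}2f^2 .
\]
Therefore
\[
 \frac{\mathrm d}{\mathrm df}\bigl(f^m(w-1)\bigr)
 =f^{m-1}\Bigl(f\frac{\mathrm dw}{\mathrm df}+m(w-1)\Bigr)
 \le-\frac{m+1}2f^{m+1}.
\]
Since $w\to1$ as $f\to0$, integration gives
$w-1\le-\frac{m+1}{2(m+2)}f^2$. This is the last inequality.
\end{proof}

Define the cost
\[
 \Gamma(p,q)=\int_0^{d(p,q)}f(s)\dd s .
\]
It is smooth where $q\ne-p$. For $q\ne\pm p$, let $e$ be the unit vector
at $p$ that points toward $q$. Then
\begin{equation}\label{eq:cost}
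 \nabla_p\Gamma=-fe,\qquad
 \nabla_p^2\Gamma=f'\,e\otimes e+f\cot\psi\,(I-e\otimes e).
\end{equation}
At $q=p$ the gradient is $0$ and the Hessian is $I$. The map
\[
 \Lambda_p(q)=-\nabla_p\Gamma(p,q)
\]
is Lambert's equal-area projection. It is a diffeomorphism from
$\Sph^m\setminus\{-p\}$ onto the open ball of radius $f(\pi)$ in
$T_p\Sph^m$. By the first identity in \eqref{eq:fprop}, its Jacobian is
$1$.

\subsection{The transport potential}
\begin{lemma}\label{lem:transport}
Let $\rho>0$ be continuous on $\Sph^m$ with $\int\rho\dd p=\omega$. There
are a semiconvex function $u$ and a measurable field $P\ge0$ of symmetric
tensors such that, at almost every point, $\det P\ge\rho$ and
\begin{equation}\label{eq:BP}
 B:P\le B:\nabla^2u+\tr B
 -\frac1{4c_m}\Bigl(|\nabla u|^2\tr B-B(\nabla u,\nabla u)\Bigr)
\end{equation}
for every symmetric $B\ge0$.
\end{lemma}
\begin{proof}
Apply (c) of Section~\ref{sec:prelim} to the measures
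$\rho\dd p/\omega$ and $\mathrm dq/\omega$. Let $u$ be given by
\eqref{eq:potential}. By \eqref{eq:fprop} and \eqref{eq:cost}, we have
$\nabla_p^2\Gamma\le I$ for $p\ne-q$. Along a geodesic through $-q$, the
derivative of $-\Gamma(\cdot,q)$ jumps upward from $-f(\pi)$ to $f(\pi)$.
So the functions $-\Gamma(\cdot,q)$ are semiconvex with constant $1$, and
so is $u$.

Let $u$ be differentiable at $p$. Since $\rho>0$, there is $q$ with
$(p,q)\in\operatorname{supp}\varpi$. The function $u+\Gamma(\cdot,q)$ has a
minimum at $p$. If $q=-p$, then $u$ would lie above a cone of slope
$f(\pi)>0$ at $p$ to first order, which contradicts differentiability. So
$q\ne-p$ and
\begin{equation}\label{eq:first}
 \nabla u(p)+\nabla_p\Gamma(p,q)=0 .
\end{equation}
Thus $q=Z(p):=\Lambda_p^{-1}(\nabla u(p))$ is determined by $p$. The map
$Z$ pushes $\rho\dd p$ forward to $\mathrm dq$.

At an Alexandrov point put
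\[
 P=\nabla^2u(p)+\nabla_p^2\Gamma(p,Z(p)).
\]
The minimum property gives $P\ge0$. By (a), the map $Z$ is differentiable
there relative to its domain. Differentiating \eqref{eq:first} gives
$P=\mathrm d\Lambda_p\circ\mathrm dZ$. Hence $|\det\mathrm dZ|=\det P$.

The set of Alexandrov points is a countable union of measurable sets on
which $Z$ is Lipschitz \cite[3.1.8]{Federer}. Let $K$ be a compact subset
of one of them. The push-forward property and the area formula give
\[
 \int_K\rho\dd p\le\int_{Z^{-1}(Z(K))}\rho\dd p=|Z(K)|\le\int_K\det P\dd p .
\]
So $\det P\ge\rho$ almost everywhere.

If $Z(p)=p$, then $\nabla u=0$ and \eqref{eq:BP} is an equality. Otherwise
$\nabla u=fe$. Both $B(e,e)$ and $\tr B-B(e,e)$ are nonnegative. So
\eqref{eq:fprop} and \eqref{eq:cost} give
\[
 B:\nabla_p^2\Gamma=f'B(e,e)+f\cot\psi\,\bigl(\tr B-B(e,e)\bigr)
 \le\tr B-\frac{f^2}{4c_m}\bigl(\tr B-B(e,e)\bigr).
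\]
This is \eqref{eq:BP}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We prove a slightly stronger form of part (i).

\begin{proposition}\label{prop:strong}
Every null convex surface satisfies
\begin{equation}\label{eq:strong}
 \int_\Sigma\Bigl(\theta+c_m\bigl(\theta|\nabla t|^2
 -\ip{S\nabla t}{\nabla t}\bigr)\Bigr)\dd\mu\ge\Psi(|\Sigma|).
\end{equation}
\end{proposition}

Since $S\ge0$, the left side is at most $J_c(\Sigma)$ for every
$c\ge c_m$. So part (i) follows.

\subsection{Strictly convex surfaces}
Assume $S>0$ and use the parametrization \eqref{eq:A}. Apply
Lemma~\ref{lem:transport} with
\[
 \rho=\frac{\omega\det A}{|\Sigma|}.
\]
The tensor $U=\cof A$ is positive definite and
$\det U=(\det A)^{m-1}$. The arithmetic--geometric mean inequality gives,
almost everywhere,
\[
 U:P\ge m(\det U\det P)^{1/m}\ge m\Bigl(\frac\omega{|\Sigma|}\Bigr)^{1/m}\det A .
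\]
Integrating, we obtain
\begin{equation}\label{eq:lower}
 \int_{\Sph^m}U:P\dd p\ge\Psi(|\Sigma|).
\end{equation}

For the upper bound, take $B=U$ in \eqref{eq:BP}. In the frame of
\eqref{eq:gauss} we have $\tr U=\theta\det A$ and
\[
 |\nabla u|^2\tr U-U(\nabla u,\nabla u)=\det A\sum_j(\theta-\kappa_j)u_j^2 .
\]
Now use \eqref{eq:parts} and Lemma~\ref{lem:cof}. They give
\begin{equation}\label{eq:upper}
 \int_{\Sph^m}U:P\dd p\le\int_{\Sph^m}\Bigl(\theta+\sum_j(\theta-\kappa_j)
 \Bigl[\kappa_jt_ju_j-\frac{u_j^2}{4c_m}\Bigr]\Bigr)\det A\dd p .
\end{equation}
Each factor $\theta-\kappa_j$ is positive. Each square bracket is at most
$c_m\kappa_j^2t_j^2$. Finally, the components of the gradient of $t$ on
$\Sigma$ are $\kappa_jt_j$, so
\[
 \sum_j(\theta-\kappa_j)\kappa_j^2t_j^2
 =\theta|\nabla t|_\Sigma^2-\ip{S\nabla t}{\nabla t}_\Sigma .
\]
Thus \eqref{eq:lower} and \eqref{eq:upper} prove \eqref{eq:strong} when
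$S>0$.

\subsection{Approximation of null convex surfaces}
Assume only $S\ge0$. Choose $t_0<\min_\Sigma t$ and put $\tau=t-t_0>0$.
Then $Y=X+\tau L$ is an immersion into the hyperplane $\{t=t_0\}$. By
\eqref{eq:shift}, its Euclidean shape operator $S_\tau$ satisfies
\[
 S_\tau\ge0,\qquad I-\tau S_\tau=(I+\tau S)^{-1}>0 .
\]
A closed connected immersed hypersurface of $\R^{m+1}$, $m\ge2$, with
positive semidefinite shape operator is embedded and bounds a convex body
\cite{dCL}.

Take the origin inside this body, and let $N$ be its Minkowski gauge. For
$\delta>0$ consider $Y_\delta=\{N+\delta|x|=1\}$. The Hessian of
$N+\delta|x|$ is positive on all vectors that are not radial. So
$Y_\delta$ has a positive definite shape operator $S^\delta$. Identify
$Y_\delta$ with $Y$ by radial projection. Then $Y_\delta\to Y$ smoothly as
$\delta\downarrow0$, and $I-\tau S^\delta>0$ for small $\delta$.

Displace $Y_\delta$ by $-\tau$ along its own null normal. By
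\eqref{eq:shift}, the resulting surfaces have positive definite null shape
operators. They converge smoothly to $\Sigma$. Passing to the limit in
\eqref{eq:strong} completes the proof of Proposition~\ref{prop:strong}.

\subsection{The equality case}
Round spheres in the hyperplanes $\{t=\text{const}\}$ give equality.
Conversely, let $c>c_m$ and $J_c(\Sigma)=\Psi(|\Sigma|)$. Since also
$J_{c_m}(\Sigma)\ge\Psi(|\Sigma|)$, we have
\begin{equation}\label{eq:vanish}
 \theta|\nabla t|^2\equiv0,\qquad
 \int_\Sigma\theta\dd\mu=mk|\Sigma|,\qquad
 k:=\Bigl(\frac\omega{|\Sigma|}\Bigr)^{1/m}.
\end{equation}

For a smooth function $\zeta$, the surfaces $X+s\zeta L$ are null convex
when $|s|$ is small. By part (i), $J_c-\Psi$ has a minimum along this
family at $s=0$. The integral $\int\theta|\nabla t|^2\dd\mu$ is
nonnegative along the family and vanishes at $s=0$. So its derivative is
zero there. Since $\Psi'(|\Sigma|)=(m-1)k$ and $\zeta$ is arbitrary,
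\eqref{eq:shift2} gives
\[
 2\sigma_2(S)=(m-1)k\,\theta\quad\text{on }\Sigma .
\]
We also have $2\sigma_2(S)\le\frac{m-1}m\theta^2$, with equality only for
multiples of $I$. So at each point either $\theta=0$ or $\theta\ge mk$. By
connectedness and \eqref{eq:vanish}, $\theta\equiv mk$. Then $S=kI$ and
$t$ is constant. A closed umbilic hypersurface of $\R^{m+1}$ is a round
sphere. This proves part (ii).

\subsection{Strict descent below the critical constant}
Let $c<c_m$. Take the profile and the number $b$ of
Lemma~\ref{lem:cone}, and apply Lemma~\ref{lem:blowup} with
$\Theta=b\Phi$. The eigenvalues $\gamma'$ and $\gamma/r$ of $D^2G$ have a
positive lower bound. So $\Sigma_\varepsilon$ has $S>0$ for small
$\varepsilon$. Part (iii) follows with
$\lambda=-\mathcal E_c(\Phi,b\Phi)$. \qed

\section{Rest mass and hyperbolic consequences}\label{sec:conseq}
\begin{proof}[Proof of Corollary~\ref{cor:mass}]
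Let $T$ be a future unit timelike vector, so that $\ip LT>0$. In an
inertial frame with time direction $T$, the normalized null normals are
$L/\ip LT$ and $\ip LT\ell$. Null convexity does not depend on the frame.
Corollary~\ref{cor:penrose} in this frame reads
\[
 -\ip\Pi T=\int_\Sigma\ip LT\,\theta_\ell\dd\mu\ge\Psi(|\Sigma|)>0 .
\]
If $\Pi$ were not future timelike, the infimum of the left side over $T$
would be at most zero. So $\Pi$ is future timelike. The infimum is then
$\sqrt{-\ip\Pi\Pi}$, attained when $T$ is parallel to $\Pi$. The equality
case follows from Corollary~\ref{cor:penrose}.
\end{proof}

\begin{remark}
Any smooth functions $h,t$ on $\Sph^m$ with $A=\nabla^2h+(h-t)I>0$ define
a surface by \eqref{eq:A}. For $m=2$, Theorem~\ref{thm:main} gives
\[
 \int_{\Sph^2}\tr A\,\Bigl(1+\tfrac23|A^{-1}\nabla t|^2\Bigr)\dd p
 \ge\Bigl(16\pi\int_{\Sph^2}\det A\dd p\Bigr)^{1/2},
\]
and $\frac23$ is optimal. With $1$ in place of $\frac23$, this is
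equivalent to the two-function form of the conjecture in \cite{MS1}.
\end{remark}

Brendle, Hung and Wang \cite{BHW} proved the next inequality for
star-shaped mean-convex hypersurfaces. Our hypothesis allows the mean
curvature to change sign.

\begin{corollary}\label{cor:hyp}
Let $\Omega$ be a bounded domain in hyperbolic space $\mathbb H^{m+1}$
with smooth connected boundary $\Sigma$. Suppose all principal curvatures
of $\Sigma$ are at least $-1$, and let $H$ be their sum. If $V$ is the
hyperbolic cosine of the distance from a fixed point, then
\[
 \int_\Sigma VH\dd\mu-m(m+1)\int_\Omega V\ge\Psi(|\Sigma|).
\]
\end{corollary}
\begin{proof}
Realize $\mathbb H^{m+1}$ as $\{\ip XX=-1,\ t<0\}$ with $V=-t$. Let $n$ be
the outward normal of $\Sigma$ in this hyperboloid, and let $B$ be the
shape operator. The function $w=V+\partial_nV$ is positive. The null
normals are
\[
 L=\frac{X+n}w,\qquad\ell=w\,(n-X).
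\]
So $S=(I+B)/w\ge0$ and $\theta_\ell=w(H-m)$. The identity
$\Delta_\Sigma V=mV-H\partial_nV$ gives
$\int_\Sigma(H\partial_nV-mV)\dd\mu=0$. The identity $\Delta V=(m+1)V$
gives $\int_\Sigma\partial_nV\dd\mu=(m+1)\int_\Omega V$. Hence the left
side equals $\int_\Sigma\theta_\ell\dd\mu$, and
Corollary~\ref{cor:penrose} applies.
\end{proof}

\section{An obstruction for surfaces with positive expansion}\label{sec:example}
In \eqref{eq:E}, the cost of the null displacement is weighted by
$\Delta G$. For a convex profile this weight controls all of $D^2G$. We now
remove the mean curvature from an annulus and leave a nonzero Hessian
there.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Choose a smooth function $\beta\ge0$ on $[0,\infty)$ which equals $m$ near
$0$ and on $[1,\infty)$, and which satisfies
\[
 \beta=0\ \text{ on }[\tfrac13,\tfrac23],\qquad
 \int_0^1\bigl(\beta(r)-m\bigr)r^{m-1}\dd r=0 .
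\]
The moment condition makes
\[
 \gamma_0(r)=r^{1-m}\int_0^r\beta(s)s^{m-1}\dd s
\]
a profile. Define $\Phi_0$ by \eqref{eq:Phi} and put
$G_0=\frac12|z|^2+\Phi_0$. Then $\Delta G_0=\beta$. On the annulus
$\frac13\le r\le\frac23$, the profile is a positive multiple of
$r^{1-m}$. So there
\[
 \Delta G_0=0,\qquad W(D^2G_0)=-|D^2G_0|^2<0 .
\]

Let $\Theta_0\ge0$ be smooth, nonzero and supported in this annulus. The
last term of \eqref{eq:E} vanishes for $\Theta=K\Theta_0$, and
\[
 \mathcal E_c(\Phi_0,K\Theta_0)
 =\mathcal E_c(\Phi_0,0)-K\int_{\R^m}\Theta_0|D^2G_0|^2\dd z .
\]
Fix $K$ so large that this is negative. By continuity,
$\mathcal E_c(\Phi,K\Theta_0)<0$ for $\Phi=(1-\eta)\Phi_0$ and small
$\eta>0$. For this choice,
\[
 \Delta G=(1-\eta)\beta+\eta m\ge\eta m .
\]
By Lemma~\ref{lem:blowup}, the surfaces $\Sigma_\varepsilon$ have
$\theta>0$ and $J_c(\Sigma_\varepsilon)<\Psi(|\Sigma_\varepsilon|)$ for
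small $\varepsilon$. For $c=1$, identity \eqref{eq:J1} shows that they
violate \eqref{eq:conj}.
\end{proof}

\section*{Statements and Declarations}
\noindent\textbf{Data availability.} The arguments use no data and no
numerical computation.\par
\noindent\textbf{Use of generative AI.} This manuscript was written by an
AI system and has not been refereed.

\end{document}
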